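\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{propertyinner}{Property}
\newenvironment{property}[1]{%
  \renewcommand\thepropertyinner{#1}%
  \propertyinner
}{\endpropertyinner}
\def\de{\delta}
\def\ep{\varepsilon}
\def\Om{\Omega}
\def\hOm{\widehat{\Omega}}
\def\si{\sigma}
\def\bE{\mathbb{E}}
\def\bN{\mathbb{N}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\F{\mathsf{F}}
\def\tn{\tilde n}
\def\id{\mathrm{id}}
\DeclareMathOperator{\Alt}{Alt}
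\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\supp}{supp}
\title{The maximal subgroups of topological full groups of Cantor minimal
systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We classify the maximal subgroups of the topological full group of an
arbitrary minimal homeomorphism $f$ of a Cantor set.  They are certain
stabilizers of closed sets, stabilizers of clopen partitions and full groups
of factors, the normal subgroups of prime index, and one conjugacy class for
each prime $p$ such that $f^p$ is minimal.  Thus the list conjectured by
Grigorchuk and Vorobets has to be extended by the last family and by nothing
else.  The main step is a theorem of Jordan type with no assumption on
supports: a subgroup that has an element of index one, is primitive on every
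orbit of $f$ and has pairwise distinct point stabilizers contains the
commutator subgroup.  The proof combines a counting argument for random
products with the theory of finite primitive groups.
\end{abstract}

\section{Introduction}

In this paper we determine all maximal subgroups of the topological full
group of a Cantor minimal system.  We start with some background on the
problem.

To know the maximal subgroups of a group is to know its primitive actions.
For the finite symmetric groups the answer has an easy part, the stabilizers
of subsets and of partitions, and a hard part, the primitive subgroups.  The
hard part rests on the O'Nan--Scott theorem and on the classification of
finite simple groups (see \cite{DM}).  For infinite groups a complete answer
is rarely available.  A finitely generated linear group has maximal subgroups
of infinite index unless it is virtually solvable \cite{MS}.  The first
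Grigorchuk group has none \cite{Per}, while some of its relatives have
countably many, all of them known \cite{FG}.  Thompson's group $V$ has
uncountably many that are pairwise non-isomorphic \cite{BBQS}.

Throughout the paper, $f$ is a minimal homeomorphism of a Cantor set $X$ and
$\cG=\F(\langle f\rangle)$ is its \emph{topological full group}.  It consists
of all homeomorphisms of the form $g(x)=f^{n_g(x)}(x)$, where the
\emph{cocycle} $n_g:X\to\bZ$ is continuous.  The mean of $n_g$ with respect
to any invariant probability measure is an integer $I(g)$, called the
\emph{index}, and $I:\cG\to\bZ$ is a homomorphism.  The group $\cG$
determines $f$ up to flip conjugacy \cite{GPS} and is amenable \cite{JM}.
Its commutator subgroup $\cG'$ is simple, and is finitely generated when $f$
is a subshift \cite{Matui}.

Grigorchuk and Vorobets \cite{GV} began the study of maximal subgroups of
$\cG$, and of ample groups in general.  They found all maximal subgroups that
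preserve a nontrivial closed set or clopen partition.  They also conjectured
that every maximal subgroup of $\cG$ is the stabilizer of a closed set, the
stabilizer of a partition into closed sets, or a normal subgroup of prime
index \cite[Conjecture 1.8]{GV}.  Recently Matui \cite{Matui1,Matui2,Matui3}
constructed many further maximal subgroups of full groups of groupoids.  In
particular, he decided when the full group of a factor is maximal, for factor
maps that are at most two-to-one.  He also showed that normalizers of full
groups of subgroupoids can be maximal without preserving any nontrivial
partition into closed sets.  These maximality proofs start from a subgroup
that already has many elements of small support.  A classification requires
control over subgroups about which nothing of this kind is known.

To state the results we need some notation.  By a \emph{factor map} we always
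mean a factor map $\pi:(X,f)\to(Y,f_Y)$ onto a Cantor minimal system.  The
elements of $\cG$ whose cocycles are constant on the fibers of $\pi$ form a
subgroup $\cG^\pi$, which is a copy of $\F(\langle f_Y\rangle)$.  We call
$\pi$ \emph{prime} if it is neither injective nor a composition of two
non-injective factor maps.  Let $K^0(X)$ be the quotient of $C(X,\bZ)$ by the
functions $\phi-\phi\circ f$.  Finally, for a prime $p$ let
\[
\cM_p=\{g\in\cG\mid n_g\text{ is constant modulo }p\}.
\]

\begin{theorem}\label{main1}
A subgroup of $\cG$ is maximal if and only if it is conjugate in $\cG$ to one
of the following groups.
\begin{itemize}
\item[(i)]
The stabilizer $\St_{\cG}(Y)$ of a closed set $Y\ne\emptyset,X$ such that
$\St_{\cG}(Y)$ acts minimally on $Y$ and no element of $\cG$ maps $Y$ onto
$X\setminus Y$.
\item[(ii)]
The stabilizer of a partition $X=U\sqcup f(U)\sqcup\dots\sqcup f^{k-1}(U)$,
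where $U$ is clopen and $k\ge2$.
\item[(iii)]
The group $\cG^\pi$, where $\pi:X\to Y$ is a prime factor map that induces a
surjection $K^0(Y)/2K^0(Y)\to K^0(X)/2K^0(X)$.
\item[(iv)]
The group $\cM_p$, where $p$ is a prime such that $f^p$ is minimal.
\item[(v)]
A normal subgroup of prime index.
\end{itemize}
\end{theorem}

Types (i) and (ii) are those of \cite{GV}, and type (iii) extends the
criterion of \cite{Matui1} to factor maps with arbitrary fibers.  Type (iv)
lies outside the conjectured list (Remark \ref{conjecture-remark}), so that
the list is complete exactly when no $f^p$ is minimal.  The groups $\cM_p$
are elementary examples, similar in spirit to those of \cite{FG} and
\cite{Matui1}.  The substance of Theorem \ref{main1} is that there are no
other maximal subgroups.  In particular, for no Cantor minimal system do the
affine, diagonal or product types of the O'Nan--Scott theorem have a
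counterpart.

Jordan proved that a finite primitive group containing a $3$-cycle contains
the alternating group.  Our second result is an analog in which the $3$-cycle
is replaced by an element of index $1$.

\begin{theorem}\label{main2}
Suppose that a subgroup $H\subset\cG$ contains an element of index $1$ and
acts primitively on every orbit of $f$, and that distinct points of $X$ have
distinct stabilizers in $H$.  Then $H$ contains $\cG'$.
\end{theorem}

The last two hypotheses are clearly necessary.  Without them we get the
following alternative.

\begin{theorem}\label{main3}
Suppose that a subgroup $H\subset\cG$ acts minimally on $X$ and contains an
element of index $1$.  Then some conjugate of $H$ is contained in a group of
type (ii) or (iv), or lies between $(\cG^\pi)'$ and $\cG^\pi$ for some factor
map $\pi$ (possibly the identity).
\end{theorem}

For subgroups generated by $f$ and one more element, the hypotheses of
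Theorem \ref{main2} can be read off from a single cocycle.

\begin{corollary}\label{main4}
Let $h\in\cG$.  The group $\langle f,h\rangle$ contains $\cG'$ if and only if
the functions $n_h\circ f^j$, $j\in\bZ$, separate points of $X$ and there is
no $k\ge2$ such that $n_h\circ f^k\equiv n_h\pmod k$.
\end{corollary}

The group $H$ in Theorem \ref{main2} is not assumed to have an element of
small support, or even a nontrivial element of finite order.  We produce such
elements by counting.  A long random product moves the points of an orbit
almost rigidly, so these products have few different restrictions to a short
interval.  On the other hand, there are exponentially many of them unless $f$
is an odometer.  The quotient of two products that agree on two suitable
intervals moves an isolated set of points.  Commutators turn it into an
element that acts as a $3$-cycle on an arbitrarily long interval.  Its action
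elsewhere is then removed inside a finite subgroup of $H$.

Several ingredients have earlier sources.  The action on sets commensurate
with a half-orbit is the one used in \cite{JM}.  Our estimate for random
products is a variant of the Carne--Varopoulos bound for centered walks
\cite{Mathieu}, and we prove it by Davies's method of exponential weights.
Exponential growth of $\cG'$ for systems other than odometers is due to Matui
\cite{MatuiII}.  Commutators of permutations whose supports barely overlap go
back to Jordan and Bochert.  The classification of finite simple groups
enters through Theorems \ref{LS} and \ref{six}.

Here is the plan of the paper.  Section \ref{sect-lines} contains
preliminaries and reduces Theorem \ref{main2} to the existence of small
$3$-cycles.  Section \ref{sect-random} treats random products, and Section
\ref{sect-blocks} treats imprimitive subgroups and factors.  In Sections
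\ref{sect-islands}, \ref{sect-finitary} and \ref{sect-finite} we construct
small $3$-cycles when $f$ is not an odometer.  Odometers are considered in
Section \ref{sect-odometer}.  The results stated above are derived in Section
\ref{sect-max}.

\section{Lines, index and $3$-cycles}\label{sect-lines}

We call the orbits of $f$ \emph{lines} and write $x+p$ for $f^p(x)$.  This
gives every line an order and a metric.  Let $x^+=\{x+p\mid p\ge0\}$.  For
$g\in\cG$ we put $\|g\|=\max|n_g|$ and $\tn_g=n_g-I(g)$, so that
$\tn_{gh}=\tn_g\circ h+\tn_h$.  The \emph{support} $\supp(g)$ is the set of
points moved by $g$.  It is clopen.  The stabilizer of a point $x$ in a group
$H$ is denoted $H_x$.

Sets $A$ and $B$ are \emph{commensurate} if their symmetric difference is
finite.  Then we put $[A:B]=|A\setminus B|-|B\setminus A|$.  If $A$ is a
$g$-invariant subset of the line of $x$, the \emph{flux} of $g$ along $A$ is
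$[B:g(B)]$, where $B$ is any subset of $A$ commensurate with $A\cap x^+$.  The
flux along a finite set is zero.  The flux along a whole line is $I(g)$
\cite[Section 5]{GPS}, and it is the sum of the fluxes along the parts of any
partition of the line into $g$-invariant sets.

It follows that for an interval $J$ of a line, $g(J)$ is obtained from
$J+I(g)$ by rearranging boundedly many points near each end.  Comparing the
sums of positions, we get a constant $C_g$, independent of $J$, such that
\begin{equation}\label{bounded-sums}
\Bigl|\sum_{x\in J}\tn_g(x)\Bigr|\le C_g .
\end{equation}

A \emph{$3$-cycle with base $V$} is an element $c\in\cG$ of order $3$ with
$\supp(c)=V\sqcup c(V)\sqcup c^2(V)$, where $V$ is clopen.  For a clopen set
$V'\subset V$, let $c|V'$ be the element that agrees with $c$ on
$V'\cup c(V')\cup c^2(V')$ and fixes all other points.  As in \cite{GV},
$\de_{U;g}$ denotes the involution that exchanges disjoint clopen sets $U$
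and $g(U)$ by means of $g$ and fixes all other points.  We use three known
facts (see \cite{Putnam} and \cite[Sections 3--5]{Matui}).
\begin{itemize}
\item[(F1)]
The group $\cG'$ is generated by the $3$-cycles that agree with $f$ on
$V\cup f(V)$, where $V$ is the base.
\item[(F2)]
There is an isomorphism $\cG/\cG'\to\bZ\oplus K^0(X)/2K^0(X)$ that sends $f$
to $(1,0)$ and $\de_{U;g}$ to $(0,[\chi_U])$.
\item[(F3)]
Every finite subset of $\St_{\cG}(x^+)$ lies in a finite subgroup
$\prod_T\Sym(T)$ of $\St_{\cG}(x^+)$.  Here $T$ runs over the towers of a
Kakutani--Rokhlin partition whose base is an arbitrarily small neighborhood
of $x$, and $\Sym(T)$ permutes the levels of $T$ by powers of $f$.
\end{itemize}

\begin{lemma}\label{flux}
Suppose a subgroup $K\subset\cG$ acts minimally and $h\in K$.  Then $h$ has
the same flux along all orbits of $K$.  Hence, if $I(h)\ne0$, the number of
$K$-orbits in a line divides $I(h)$.
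\end{lemma}

\begin{proof}
Let $J(x)$ be the set of integers $j$ with $|j|\le\|h\|$ and
$x+j\in\Orb_K(x)$.  The flux along $\Orb_K(x)$ is determined by $J(x)$ and the
values $n_h(x+j)$, $|j|\le\|h\|$.  We have $J(y)\supset J(x)$ for all $y$ close
to $x$.  So the flux is constant in a neighborhood of a point where $|J(x)|$
is largest.  Every orbit of $K$ meets this neighborhood.
\end{proof}

Part (b) of the next lemma is a form of a theorem of Boyle (see \cite{GPS}).

\begin{lemma}\label{Boyle}
(a) Let $\theta:\bZ\to\bZ$ be a bijection such that $\theta$ and
$\theta^{-1}$ are $L$-Lipschitz and $\theta(p)\to+\infty$ as $p\to+\infty$.
Then $\theta(q)>\theta(p)$ whenever $q>p+L^2$.

(b) If $f_1\in\cG$ has the same orbits as $f$, then $f_1$ is conjugate in
$\cG$ to $f$ or $f^{-1}$.
\end{lemma}

\begin{proof}
(a) If $q>p$ and $\theta(q)<\theta(p)$, then $|\theta(q')-\theta(p)|\le L$ for
some $q'\ge q$.  Hence $q-p\le q'-p\le L^2$.

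(b) By compactness, $f\in\F(\langle f_1\rangle)$.  So the maps
$p\mapsto f_1^p(x)$ are bi-Lipschitz, uniformly in $x$.  Each of them
preserves or reverses the ends of the line, according to whether $I(f_1)$ is
$1$ or $-1$.  Replacing $f_1$ by $f_1^{-1}$, assume that $I(f_1)=1$.  By (a),
the forward $f_1$-orbit $P(x)$ differs from $x^+$ only at a bounded distance
from $x$.  Let $\gamma(x)$ be the unique point of the line of $x$ with
$[x^+:P(\gamma(x))]=0$.  Then $\gamma$ has a locally constant cocycle and
$\gamma f=f_1\gamma$.  In particular, $\gamma$ is a bijection, so
$\gamma\in\cG$.
\end{proof}

We write $[a,b]=aba^{-1}b^{-1}$.  The following lemma is checked directly.

\begin{lemma}\label{commutator}
Let $a,b$ be permutations of a set and $V=\supp(a)\cap\supp(b)$.  Then
$\supp[a,b]\subset V\cup a(V)\cup b(V)$.  If $a(V)$ and $b(V)$ are disjoint
from $V$, then $[a,b]$ is the product of the cycles $(v\;a(v)\;b(v))$,
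$v\in V$.
\end{lemma}

Let a group act on a finite set $Z$ with $|Z|\ge5$.  We say that a subgroup
\emph{covers} $\Alt(Z)$ if its image in $\Sym(Z)$ contains $\Alt(Z)$.

\begin{lemma}\label{cover}
If two subgroups cover $\Alt(Z)$ and normalize each other, then their
intersection covers $\Alt(Z)$.  If a subgroup acts nontrivially on $Z$ and is
normalized by a subgroup that covers $\Alt(Z)$, then it covers $\Alt(Z)$.
\end{lemma}

\begin{proof}
The intersection contains the mutual commutator, and $\Alt(Z)$ is perfect.  A
nontrivial subgroup of $\Sym(Z)$ normalized by $\Alt(Z)$ contains $\Alt(Z)$.
\end{proof}

We shall often use that a nonempty graph invariant under a primitive group is
connected, and that a family of ordinary $3$-cycles whose supports form a
connected hypergraph generates the alternating group on the union of the
supports.  Most of the paper is spent on establishing the following property
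for a subgroup $H\subset\cG$.

\begin{property}{LC}[local cycles]\label{prop-LC}
For every point $x$, neighborhood $U$ of $x$ and closed set $E\ne X$, the
group $H$ contains a $3$-cycle $c$ with a base $V$ such that $x\in V\subset U$
and $c(V)\cup c^2(V)$ is disjoint from $E$.
\end{property}

\begin{proposition}\label{LC-suffices}
If $H$ is primitive on every line and has Property \ref{prop-LC}, then
$H\supset\cG'$.
\end{proposition}

\begin{proof}
Let $c\in H$ be a $3$-cycle with base $B$ and $\supp(c)\ne X$.  We claim that
$c|B'\in H$ for every clopen $B'\subset B$.  Each point of $B$ has arbitrarily
small neighborhoods $V\subset B$ that are bases of $3$-cycles $e\in H$ with
$e(V)\cup e^2(V)$ disjoint from $\supp(c)$.  Suppose $c'=c|B'$ is in $H$ and
put $V'=B'\cap V$.  By Lemma \ref{commutator}, $[c',e]$ is a $3$-cycle on the
sets $V',c(V'),e(V')$.  Together with its conjugate by $c'$ it generates the
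alternating group on $V',c(V'),c^2(V'),e(V')$.  Hence $c|V'$ and
$c|(B'\setminus V)$ belong to $H$.  As the sets $V$ generate the Boolean
algebra of clopen subsets of $B$, the claim follows.

Call a cycle $(x\;x+i\;x+j)$ on a line \emph{realized} if, for all
sufficiently small clopen $V\ni x$, the group $H$ contains the $3$-cycle that
permutes $V,f^i(V),f^j(V)$ in the same way by powers of $f$.  By Property
\ref{prop-LC} and the claim, every line carries a realized cycle.  The
realized cycles are permuted by conjugation with $H$, so by primitivity they
generate the finitary alternating group of the line.  Any cycle of length $3$
that is a product of realized cycles is realized.  Therefore
$(x\;x+1\;x+2)$ is realized for every $x$.  By compactness, $H$ contains all
the generators in (F1).
\end{proof}

\section{Random products}\label{sect-random}

In this section we show that a long random product moves all points of a long
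interval by nearly the same amount.

\begin{definition}
A finite set $S\subset\cG$ is \textbf{linking} if $\id\in S$ and for every
$x\in X$ some $s\in S$ maps $x$ to $x+1$.  An element $g\in\cG$ is
\textbf{positive} if $n_g>0$ everywhere.
\end{definition}

By compactness, a subgroup that is transitive on every line contains a
linking set.

\begin{lemma}\label{concentration}
Let $S$ be a linking set and $\Sigma_0\subset\cG$ a finite nonempty set.
There is a constant $C$ with the following property.  Let $n,\de\ge1$, let
$Z\subset X$ be finite, and let $t\in\cG$ be an element of index $0$ such that
$t^{\pm1}$ move every point within distance $Cn\de$ of $Z$ by at most $\de$.
Choose $s_j\in S$, $b_j\in\Sigma_0$, $\si_j\in\{1,-1\}$ and $\ep_j\in\{0,1\}$
uniformly and independently, and put
\[
c_j=s_jb_j,\qquad w_j=t^{\si_j\ep_j}c_j\cdots t^{\si_1\ep_1}c_1 .
\]
Then, with probability at least $1/2$,
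\[
|\tn_{w_j}(z)|\le\de\sqrt n\,\log\bigl(Cn^2\de|Z|\bigr)
\quad\text{for all $z\in Z$ and $j\le n$.}
\]
\end{lemma}

\begin{proof}
Fix $z\in Z$ and identify its line with $\bZ$.  Let
$\lambda=\pm1/(\de\sqrt n)$.  For a finitely supported real function $\psi$ on
$\bZ$ put
\[
(T_h\psi)(p)=e^{\lambda\tn_h(p)}\psi(h(p)),\qquad
\nabla\psi(p)=\psi(p+1)-\psi(p).
\]
Then $T_{hh'}=T_{h'}T_h$.  Norms of functions are $\ell^2$ norms, and $C_1$
stands for various positive constants depending only on $S$ and $\Sigma_0$.
If $T$ is a random operator and $T'$ is an independent copy of it, then
\begin{equation}\label{variance}
\|\bE T\psi\|^2=\bE\|T\psi\|^2-\tfrac12\bE\|T\psi-T'\psi\|^2 .
\end{equation}

First take $T=T_c$, where $c=c_1$.  Expanding the exponential and summing by
parts with the help of \eqref{bounded-sums}, we get
\[
\|T_c\psi\|^2=\sum_pe^{-2\lambda\tn_{c^{-1}}(p)}\psi(p)^2
\le(1+C_1\lambda^2)\|\psi\|^2+C_1|\lambda|\,\|\psi\|\,\|\nabla\psi\|.
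\]
We also have $\|T_c\psi-\psi\circ c\|\le C_1|\lambda|\,\|\psi\|$, and
$\sum_{s\in S}\|\psi\circ sb-\psi\circ b\|^2\ge\|\nabla\psi\|^2$ for
$b\in\Sigma_0$ because $S$ is linking.  So the term subtracted in
\eqref{variance} is at least
$C_1^{-1}\|\nabla\psi\|^2-C_1\lambda^2\|\psi\|^2$.  Completing the square
gives $\|\bE T_c\psi\|\le(1+C_1/n)\|\psi\|$.

Next take $T=T_{t^{\si_1\ep_1}}$ and assume that $|n_{t^{\pm1}}|\le\de$ on the
support of $\psi$.  Put $\eta=\|\psi\circ t-\psi\|$.  Since
$|\lambda|\de=n^{-1/2}$,
\begin{align*}
\|T_t\psi\|^2+\|T_{t^{-1}}\psi\|^2
&=\sum_p\Bigl(e^{2\lambda n_t(p)}\psi(t(p))^2
+e^{-2\lambda n_t(p)}\psi(p)^2\Bigr)\\
&\le(2+C_1/n)\|\psi\|^2+C_1n^{-1/2}\|\psi\|\,\eta .
\end{align*}
The term subtracted in \eqref{variance} is at least
$C_1^{-1}\eta^2-C_1\|\psi\|^2/n$.  Again
$\|\bE T\psi\|\le(1+C_1/n)\|\psi\|$.

Let $J$ be an interval of radius $C_1n\de$ about $z$ that contains all
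possible values of $w_j(z)$.  The operator $\bE T_{w_j}$ is a product of $2j$
operators of the two kinds just considered.  When they are applied in turn to
$\chi_J$, the supports stay within distance $Cn\de$ of $z$ if $C$ is large
enough.  Therefore
\[
\bE e^{\lambda\tn_{w_j}(z)}=(\bE T_{w_j}\chi_J)(z)
\le(1+C_1/n)^{2n}\|\chi_J\|\le C_1\sqrt{n\de}.
\]
It remains to apply Markov's inequality for both signs of $\lambda$ and to sum
over $z$ and $j$.
\end{proof}

Unless $t$ is specified, the lemma is applied with $t=\id$ and $\de=1$.  From
now on we consider subgroups $H\subset\cG$ with the following property.

\begin{property}{MI}[minimality and index one]\label{prop-MI}
The group $H$ acts minimally on $X$ and contains an element of index $1$.
\end{property}

By Lemma \ref{flux}, such a group is transitive on every line.  So it contains
a linking set, and all its sufficiently large finitely generated subgroups
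have Property \ref{prop-MI} as well.

\begin{lemma}\label{positive}
A group $H$ with Property \ref{prop-MI} contains a positive element.
\end{lemma}

\begin{proof}
Take a linking set $S\subset H$ and $b\in H$ such that $I(sb)\ge1$ for all
$s\in S$.  A product $w$ of $n$ elements of $Sb$ satisfies $I(w)\ge n$ and
$\|w\|=O(n)$.  Fix $x\in X$.  By Lemma \ref{concentration}, for large $n$ we
can choose $w$ so that $n_w>0$ on the interval from $x$ to $x+\|w\|$.  Then
$w(x^+)\subset x^+$.

The same inclusion holds at all points close to $x$.  By minimality, such
points occur in every line with gaps at most some $L$.  Hence $n_{w^j}\ge-L$
for all $j\ge0$.  So a finite orbit of $w$ has at most $2L+1$ points.  If the
orbit of $y$ is infinite, then the $j+1$ points $y,\dots,w^j(y)$ lie between
$y-L$ and $w^j(y)+L$, so that $n_{w^j}(y)\ge j-2L$.

Put $v=w^{(2L+1)!}$ and $P=\Fix(v)$.  Then $P$ is clopen, $P\ne X$, and
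$n_{v^j}\to+\infty$ uniformly outside $P$.  By minimality and compactness,
there are $h_1,\dots,h_r\in H$ with $\bigcap_ih_i(P)=\emptyset$.  For large
$j$ the cocycle of $h_iv^jh_i^{-1}$ is zero on $h_i(P)$ and positive
elsewhere.  The product of these $r$ elements is positive.
\end{proof}

Note that a positive element has finitely many orbits in each line, and each
of them is unbounded in both directions.

\section{Blocks and factors}\label{sect-blocks}

In this section we describe what happens when one of the last two hypotheses
of Theorem \ref{main2} fails.

\begin{lemma}\label{blocks}
Let $H$ have Property \ref{prop-MI}.  An $H$-invariant partition of a line
either is the partition into points or has finitely many parts.
\end{lemma}

\begin{proof}
Let $g\in H$ be positive.  The parts fall into finitely many $g$-orbits.  If
the parts are infinite, then each of them contains two points of one
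$g$-orbit and so is periodic under $g$.  Hence there are finitely many parts.

Suppose the parts have finite size $b$.  Then $\langle g\rangle$ permutes them
freely.  Choose one part in each $g$-orbit of parts, and let $B$ be the union
of their images under $g^j$, $j\ge0$.  The set $B$ is commensurate with a
half-line $x^+$.  So $I(h)=[B:h(B)]$ is divisible by $b$ for every $h\in H$,
and $b=1$.
\end{proof}

\begin{proposition}\label{imprimitive}
Suppose $H$ has Property \ref{prop-MI} and is imprimitive on some line.  Then
a conjugate of $H$ is contained in a group of type (ii) or (iv) from Theorem
\ref{main1}.
\end{proposition}

\begin{proof}
By Lemma \ref{blocks}, $H$ has a normal subgroup $K$ of finite index that is
not transitive on that line.

Suppose first that $K$ does not act minimally.  The $H$-translates of a
minimal closed $K$-invariant set form a partition of $X$ into finitely many
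clopen sets $V_1,\dots,V_k$, $k\ge2$, which is preserved by $H$.  Take
$h_i\in H$ with $h_i(V_1)=V_i$ and $h_1=\id$, and let $f_{V_1}$ be the first
return map to $V_1$.  Let $f_1$ be equal to $h_{i+1}h_i^{-1}$ on $V_i$ for
$i<k$ and to $f_{V_1}h_k^{-1}$ on $V_k$.  Then $f_1\in\cG$ has the same orbits
as $f$ and permutes the sets $V_i$ cyclically.  By Lemma \ref{Boyle}, a
conjugate of $H$ lies in a group of type (ii).

Now suppose $K$ acts minimally.  For $h\in H$, the set of points $x$ with
$h(x)\in\Orb_K(x)$ is open and $K$-invariant, so it is empty or equal to $X$.
Enlarge $K$ by all $h$ for which it is $X$.  This does not change the orbits
of $K$, and now $H/K$ acts simply transitively on the $K$-orbits in every
line.  Let $k=|H/K|\ge2$.  By Lemma \ref{flux}, $I(K)\subset k\bZ$, whence
$K=H\cap I^{-1}(k\bZ)$.  Take $u\in H$ of index $1$.  For fixed $j$, the
conditions $x+j\in u^i(\Orb_K(x))$, $0\le i<k$, are open and define a
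partition of $X$.  Hence they are clopen.  Since $K$ contains a positive
element, it follows that the map $\kappa$ sending each point to the next point
of its $K$-orbit belongs to $\cG$.

Put $P(x)=\Orb_K(x)\cap x^+$, and let $f_1(x)$ be the unique point of
$u(\Orb_K(x))$ such that $[u(P(x)):P(f_1(x))]=0$.  The map $f_1$ has a locally
constant cocycle and commutes with $\kappa$, so $f_1\in\cG$.  The element
$u^k\in K$ has flux $1$ along every $K$-orbit, which gives $f_1^k=\kappa$.
Thus $f_1$ has the same orbits as $f$.  After a conjugation we may assume that
$f_1=f^{\pm1}$.  Then $f^k$ has the same orbits as $K$ and so is minimal, and
$n_h$ is constant modulo $k$ for all $h\in H$.  Hence $H\subset\cM_p$ for any
prime $p$ dividing $k$, and $f^p$ is minimal.
\end{proof}

\begin{proposition}\label{straighten}
Suppose $H$ has Property \ref{prop-MI} and infinitely many subgroups of $H$
occur as point stabilizers.  Then, after $H$ is replaced by a conjugate in
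$\cG$, there is a factor map $\pi$ such that $H\subset\cG^\pi$, and
$\pi(x)=\pi(y)$ if and only if $H_x=H_y$.
\end{proposition}

\begin{proof}
Put $\pi(x)=H_x$.  This is a continuous $H$-equivariant map to $\{0,1\}^H$.
Its image $Y$ is infinite and minimal under $H$, so it is a Cantor set.  Every
line has dense image in $Y$.  By Lemma \ref{blocks}, $\pi$ is injective on
every line.

If $\pi(x)=\pi(y)$, then $\theta_{xy}(h(x))=h(y)$ defines an $H$-equivariant
bijection between the lines of $x$ and $y$.  Since $H$ contains a linking set,
all maps $\theta_{xy}$ are $L$-Lipschitz for one constant $L$.  Since they
commute with a positive element, they preserve the ends of the lines.  Let $U$
be the preimage of a small nonempty clopen subset of $Y$.  By compactness, we
can choose it so that distinct points of $U$ on one line are at distance more
than $L^2$.  By Lemma \ref{Boyle}(a), the maps $\theta_{xy}$ preserve the
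order of points of $U$.

Enumerate $H$ as $h_1=\id,h_2,\dots$, and let $j(x)$ be the least $j$ with
$h_j(x)\in U$.  The function $j$ is locally constant, hence bounded, and it is
constant on fibers of $\pi$.  Order the points of each line lexicographically
by the pairs $(h_{j(x)}(x),j(x))$.  This order is isomorphic to that of $\bZ$
and is preserved by the maps $\theta_{xy}$.  Its successor map $f_1$ belongs
to $\cG$, has the same orbits as $f$ and commutes with all $\theta_{xy}$.
Hence $f_1$ descends to $Y$, and the cocycles of elements of $H$ with respect
to $f_1$ are constant on fibers of $\pi$.  By Lemma \ref{Boyle}(b), a
conjugation makes $f_1=f^{\pm1}$.
\end{proof}

We give a name to the hypotheses of Theorem \ref{main2}.

\begin{property}{J}[Jordan conditions]\label{prop-J}
The group $H$ contains an element of index $1$, is primitive on every line,
and $H_x\ne H_y$ whenever $x\ne y$.
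\end{property}

\begin{lemma}\label{suborbits}
Let $H$ have Property \ref{prop-J}.  Then $I(H_y)\ne\{0\}$ for every $y\in X$,
and the orbit of $x$ under $H_y$ is infinite for every $x\ne y$.
\end{lemma}

\begin{proof}
The subgroup $H_y$ is maximal in $H$, so it cannot lie in the kernel of the
surjection $I:H\to\bZ$.

Suppose the orbit of $x$ under $H_y$ is finite, and let $g\in H$ be positive.
The line of $y$ is a finite union of $g$-orbits, and hence so is the $H$-orbit
of the pair $(x,y)$.  Each $g$-orbit of pairs contains at most one pair with
first entry $x$.  So the orbit of $y$ under $H_x$ is finite too, and $H_x$ and
$H_y$ are commensurable.  Exchanging $x$ and $y$ if necessary, take
$h\in H_x\setminus H_y$.  The distinct points $y$ and $h(y)$ have
commensurable stabilizers.  By primitivity, so do all points of the line of
$y$.  Then all orbits of $H_y$ on this line are finite, which gives
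$I(H_y)=\{0\}$, a contradiction.
\end{proof}

\section{Isolated supports}\label{sect-islands}

Recall that $f$ is an \emph{odometer} if there are clopen partitions of $X$
into sets of arbitrarily small diameter that are permuted cyclically by $f$.
In this section and the next one we assume that $f$ is not an odometer and
that $H$ has Property \ref{prop-J}.  We begin by finding exponentially many
distinct products.

\begin{lemma}\label{free}
After $H$ is replaced by a conjugate in $\cG$, there are a linking set
$S\subset H$ and elements $a,g\in H$ with the following properties.  The
elements $sa^\ep g$, where $s\in S$ and $\ep\in\{0,1\}$, are positive.  For
any fixed $s_1,\dots,s_N\in S$, the $2^N$ products
$s_Na^{\ep_N}g\cdots s_1a^{\ep_1}g$ are distinct.
\end{lemma}

\begin{proof}
Write $H$ as an increasing union of finitely generated subgroups $H^{(n)}$
with Property \ref{prop-MI}.  Suppose each of them has finitely many point
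stabilizers.  Then the partition of $X$ according to the stabilizer in
$H^{(n)}$ is clopen and $H^{(n)}$-invariant, and by Property \ref{prop-J} the
diameters of its parts tend to $0$.  For large $n$, on each part $f$ agrees
with an element of a fixed linking set in $H^{(1)}$, so $f$ permutes the
parts.  Then $f$ is an odometer, a contradiction.

So some $K=H^{(n)}$ has infinitely many point stabilizers.  Conjugate $H$ so
that the conclusion of Proposition \ref{straighten} holds for $K$.  Choose a
linking set $S$ that generates $K$ and a positive element $g_0\in K$.  The
sequence $(n_s(x+p))_{s\in S,\,p\in\bZ}$ determines $K_x$ and is determined by
it.  These sequences form an infinite subshift, so two distinct ones agree for
all $p<0$.  Thus we get points $x,x'$ such that $K_{x+p}\ne K_{x'+p}$ for all
$p$, while for each $h\in K$ we have $n_h(x+p)=n_h(x'+p)$ if $p$ is
sufficiently negative.

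Let $\Theta_R$ be the set of bijections $\theta$ from the line of $x$ to the
line of $x'$ with $\theta(x+p)=x'+p$ for all $p\le-R$.  The group $K$ acts on
$\bigcup_R\Theta_R$ by $h\cdot\theta=h\theta h^{-1}$.  Since $g_0$ is positive,
there is a bijection $\theta_\infty\in\bigcup_R\Theta_R$ with the following
property: for any $R$ and $R'$ and all large $m$, we have
$g_0^m\cdot\theta=\theta_\infty$ on $\{x+p\mid p\le R'\}$ for every
$\theta\in\Theta_R$.  Indeed, $g_0^{-m}$ moves this set far to the left, where
$\theta$ is the map $x+p\mapsto x'+p$ and commutes with $g_0$.

The map $\theta_\infty$ is not $K$-equivariant, because it does not preserve
stabilizers.  So $(a\cdot\theta_\infty)(y)\ne\theta_\infty(y)$ for some $a\in K$
and some point $y$.  Choose $R$ so that all $sa^\ep\cdot\theta_\infty$ lie in
$\Theta_R$, and put $g=g_0^m$ with $m$ large.  Then the elements $sa^\ep g$
are positive and map $\Theta_R$ into itself.  Moreover,
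$(a^\ep g\cdot\theta)(y)=(a^\ep\cdot\theta_\infty)(y)$ for all
$\theta\in\Theta_R$.  Hence a product $w$ as in the lemma determines $\ep_N$
through the value $(s_N^{-1}w\cdot\theta)(y)$.  Now cancel the factor
$s_Na^{\ep_N}g$ and continue.
\end{proof}

We fix this conjugate of $H$.  Put $\Sigma_0=\{g,ag\}$, $\Sigma=S\Sigma_0$ and
$L=\max_{c\in\Sigma}\|c\|$.  Let $\Om$ be a union of $k$ distinct lines with
chosen points $z_1,\dots,z_k$.  The \emph{position} of $z_i+p$ is $p$, and
$\Om[\alpha,\beta]$ is the set of points of $\Om$ with positions in
$[\alpha,\beta]$.

\begin{proposition}\label{island}
For all large $N$ there are an element $t\in H$ of index $0$ and numbers
$\rho$, $R$ and $\alpha\le\beta$ such that, as $N\to\infty$, we have
$\rho\to\infty$, $R/\rho\to\infty$ and
\begin{itemize}
\item[(i)]
$t$ is a product of $O(\rho^{1.9})$ elements of $\Sigma\cup\Sigma^{-1}$, and
$\alpha,\beta=O(\rho^{1.9})$;
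\item[(ii)]
$n_t=O(\rho)$ uniformly on $\Om[-\rho^2,\rho^2]$;
\item[(iii)]
$t$ moves some point of $\Om[\alpha,\beta]$ and fixes all points of
$\Om[\alpha-R,\beta+R]$ outside $\Om[\alpha,\beta]$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{concentration}, a random product $w$ of $N$ elements of $\Sigma$
satisfies $|\tn_w|\le N^{0.6}$ on $\Om[-N^7,N^7]$ with probability at least
$1/2$.  Fixing $s_1,\dots,s_N$ suitably and using Lemma \ref{free}, we get
$2^{N-1}$ distinct products with this property.  Their indices take $O(N)$
values.  Put $D_0=N^{1.5}$.  Products with a given index have at most
$\exp(O(N^{0.9}\log N))$ different restrictions to
\[
\Om[-D_0-N^{0.9},-D_0]\cup\Om[D_0,D_0+N^{0.9}].
\]
Hence two distinct products $u,v$ have the same index and the same
restriction.  The element $t_0=u^{-1}v\ne\id$ has index $0$ and fixes both
intervals pointwise.  Also, $\|t_0\|\le2LN$ and
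$|n_{t_0^{\pm1}}|\le2N^{0.6}$ on $\Om[-N^7/2,N^7/2]$.

If $t_0$ moves a point of $\Om[-D_0,D_0]$, take $t=t_0$, $\rho=N^{0.8}$,
$R=N^{0.9}$ and $[\alpha,\beta]=[-D_0,D_0]$.

Otherwise let $D$ be the least positive integer such that $t_0$ moves
$z_1+D$.  It exists by minimality of $f$, and $D>N^{1.5}$.  We have no upper
bound on $D$, so we repeat the counting at the scale $D$, with $t_0$ as a new
letter.  We have $|n_{t_0^{\pm1}}|\le\de=2D^{0.4}$ on $\Om[-2D^2,2D^2]$.  This
follows from the local bound if $D\le N^3$, and from the bound on $\|t_0\|$ if
$D>N^3$.  Apply Lemma \ref{concentration} to $t_0$ with
$n=\lfloor D/L\rfloor$.  It gives $c_j\in\Sigma$ and $\si_j=\pm1$ such that at
least $2^{n-1}$ sequences $\ep\in\{0,1\}^n$ produce an element
\[
w_\ep=t_0^{\si_n\ep_n}c_n\cdots t_0^{\si_1\ep_1}c_1
\]
with $|\tn_{w_\ep}|\le D^{0.95}$ on $\Om[-D^2,D^2]$.  All $w_\ep$ have the
same index.

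The elements $w_\ep$ have distinct restrictions to $\Om[0,D]$.  To see this,
put $v_j=c_j\cdots c_1$ and $t_j=v_j^{-1}t_0v_j$, so that
$w_\ep=v_nt_n^{\si_n\ep_n}\cdots t_1^{\si_1\ep_1}$.  Let
$y_j=v_j^{-1}(z_1+D)$.  As the elements $c_i$ are positive and $nL\le D$, the
point $v_i(y_j)$ has position in $[0,D)$ for $0\le i<j$.  So $y_j\in\Om[0,D]$
is moved by $t_j$ and fixed by $t_1,\dots,t_{j-1}$.  If $j$ is the last place
where $\ep$ and $\ep'$ differ, then $w_\ep(y_j)\ne w_{\ep'}(y_j)$.

Our $2^{n-1}$ elements have only $\exp(o(D))$ different restrictions to
\[
\Om[-D^{0.99},-1]\cup\Om[D+1,D+D^{0.99}].
\]
Take two of them, $w_\ep\ne w_{\ep'}$, with the same restriction, and put
$t=w_\ep^{-1}w_{\ep'}$.  This is a product of $O(nN)=O(D^{5/3})$ elements of
$\Sigma\cup\Sigma^{-1}$.  Conditions (i)--(iii) hold with $\rho=D^{0.95}$,
$R=D^{0.99}$ and $[\alpha,\beta]=[0,D]$.
\end{proof}

\section{Finitary permutations}\label{sect-finitary}

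We keep the assumptions and notation of Section \ref{sect-islands}.  Our aim
is the following property of $H$.

\begin{property}{FA}[finitary approximation]\label{prop-FA}
For every finitely supported permutation $\si$ of $X$ that preserves all lines
and every finite set $Z\subset X$, there is $h\in H$ with $h(z^+)=\si(z^+)$ for
all $z\in Z$.
\end{property}

Since $\{z\}=z^+\setminus(z+1)^+$, we can require in addition that
$h(z)=\si(z)$ for $z\in Z$.

Proposition \ref{island} provides a sequence of elements, and it is convenient
to treat this sequence as one object.  Fix a free ultrafilter on $\bN$.  We
consider sequences, indexed by $N$, of numbers, points, finite sets and
elements of $H$, and we omit the index.  Equalities, inequalities and
$O$-estimates are required to hold for almost all $N$, and limits are taken
along the ultrafilter.  If a statement holds for every sequence of choices
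from given finite sets, then for almost all $N$ it holds for all these choices
at once, as we see by making the worst choice for each $N$.

Let $\rho$ be the sequence from Proposition \ref{island}, and let $\hOm$ be
the set of sequences of points of $\Om$ with position $O(\rho^{1.9})$.  Each
$p\in\hOm$ lies on one of the $k$ lines and has a limit $\lim p\in X$.  As
cocycles are locally constant, the $H$-orbit of $p$ is $p+\bZ$, and it is
isomorphic as an $H$-set to the line of $\lim p$.  Two points of $\hOm$ are in
the same \emph{zone} if their positions differ by $O(\rho)$.

\begin{definition}
A sequence $h$ of elements of $H$ is \textbf{tame} if it is a product of
$O(\rho^{1.9})$ elements of some fixed finite subset of $H$ and
$\tn_h(p)=O(\rho)$ for every $p\in\hOm$.
\end{definition}

Tame sequences form a group $\cT$ that acts on $\hOm$.  An element $h\in\cT$
permutes the zones, shifting them by $I(h)$.  The group $\cT$ contains $H$,
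the element $t$ of Proposition \ref{island}, and every product of $O(\rho)$
elements of a fixed finite subset of $H$.

For any constant $C$ there is a \emph{path} $w_m$, $|m|\le C\rho^{1.9}$, such
that $w_0=\id$, $w_{m+1}w_m^{-1}\in\Sigma$, and $w_m$ is tame for every
sequence $m$.  Indeed, by Lemma \ref{concentration} there is a product of
$2\lceil C\rho^{1.9}\rceil$ elements of $\Sigma$ all of whose partial products
satisfy $|\tn|\le\rho$ on $\Om[-\rho^2,\rho^2]$.  It remains to multiply these
partial products on the right by the inverse of the middle one.  The index of
$w_m$ increases with steps between $1$ and $L$.  Hence $\cT$ is transitive on
zones.

\begin{lemma}\label{finite-support}
Some tame element of index $0$ moves a finite nonzero number of points of some
zone.
\end{lemma}

\begin{proof}
Let $t,\alpha,\beta$ be as in Proposition \ref{island}, and let $A$ be the set
of points of $\Om[\alpha,\beta]$ moved by $t$.  It is $t$-invariant.  For
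every tame $h$ and every zone that meets $h(A)$, the points of the zone moved
by $hth^{-1}$ are exactly those of $h(A)$.

Let $A_i$ be the part of $A$ on the $i$-th line.  For a long enough path $w_m$
put
\[
d(m)=\min_i\bigl(\min w_m(A_i)-\max A_i\bigr),
\]
where $i$ runs over the lines meeting $A$.  Then $d(0)\le0$ and
$1\le d(m+1)-d(m)\le L$.  Choose $m$ with $0<d(m)\le L$, and put $A'=w_m(A)$
and $t'=w_mtw_m^{-1}$.  On a line where the minimum is attained, let $p$ be
the last point of $A$ and $p'$ the first point of $A'$.  Put $q'=t'(p')$, so
that $q'>p'$.

We claim that for some $s\in H$ exactly one of the points $s(p')$, $s(q')$
belongs to $A$.  If $q'-p'\to\infty$, any $s$ with $s(p')=p$ will do.
Otherwise $p',q'\in p+\bZ$.  By primitivity, the edges $\{s(p'),s(q')\}$,
$s\in H$, form a connected graph on $p+\bZ$.  As $p\in A$ and $p+1\notin A$,
one of these edges leaves $A$.

Thus, on the zone of $p$, the element $t''=st's^{-1}$ does not preserve the
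support of $t$ and so does not commute with $t$.  On each line $A'$ lies to
the right of $A$, whence $|A\cap s(A')|\le k\|s\|$.  By Lemma
\ref{commutator}, $[t,t'']$ moves finitely many points of this zone.
\end{proof}

We call points $p,q$ of one zone \emph{twins} if $\lim(p+j)=\lim(q+j)$ for
every sequence of integers $j=O(\rho^{1.9})$.  This is an equivalence
relation.  The cocycle of a tame element takes equal values at twins, so tame
elements map twins to twins.

\begin{lemma}\label{twins}
Suppose points $p,q$ of one zone are not twins.  Then $\lim w(p)\ne\lim w(q)$
for some $w\in\cT$, and the orbit of $p$ under the stabilizer $\cT_q$ is
infinite.
\end{lemma}

\begin{proof}
Take $j=O(\rho^{1.9})$ with $\lim(p+j)\ne\lim(q+j)$ and a long enough path
$w_m$.  Suppose that $\lim w_m(p)=\lim w_m(q)$ for every sequence $m$.  Then,
for almost all $N$, the cocycles of all elements of $\Sigma\cup\Sigma^{-1}$
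agree at $w_m(p)$ and $w_m(q)$ for all $m$.  By induction, $w_m$ moves $p$ and
$q$ by the same amount $j_m$.  Choosing $m$ with $|j_m-j|\le L$, we get
$\lim(p+j)=\lim(q+j)$, a contradiction.

If $y=\lim w(q)$ differs from $\lim w(p)$, then $w^{-1}H_yw\subset\cT_q$, and
this group has an infinite orbit through $p$ by Lemma \ref{suborbits}.
\end{proof}

\begin{proposition}\label{one-line}
There is a line $O\subset\Om$ with the following property.  For every $z\in O$
and every finite set $Z\subset\Om$ there is $h\in H$ such that
$h(y^+)=\si(y^+)$ for all $y\in Z$, where $\si=(z\;z+1\;z+2)$.
\end{proposition}

\begin{proof}
Let $t_1$ be the element from Lemma \ref{finite-support}, and let $A$ be its
finite support in the corresponding zone.  The set $A$ is a union of classes
of twins.  Fix $q\in A$, let $O$ be its line and $Q$ its class of twins.  If
two distinct points of $Q$ were on one line, at distance $P$, then their
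shifts by all multiples of $P$ would be in $Q$, which is impossible as $Q$ is
finite.  So $Q$ has at most one point on each line.  Every point of $\hOm$ on
the line $O$ has the form $q+j$, and its class of twins is $Q+j$.

Call a tame element of index $0$ \emph{special} on a zone if it acts there as
a cycle on three points of $O$, repeated on their twins, and fixes the other
points of the zone.

The group $\cT_q$ preserves the zone of $q$ and fixes $Q$ pointwise.  By Lemma
\ref{twins}, it has no finite orbit meeting $A\setminus Q$.  Recall Neumann's
lemma \cite{Neumann}: if no point of a finite set has a finite orbit, then
some element of the group moves this set off any given finite set.  So there
is $h\in\cT_q$ with $A\cap h(A)=Q$.  Both $t_1$ and $ht_1h^{-1}$ map $Q$ to a
different class of twins.  By Lemma \ref{commutator}, their commutator is
special on the zone of $q$.

Call two points on the line $O$ \emph{joined} if they are equal, or lie in one
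zone and are both moved by an element special on that zone.  Two cycles of
length $3$ with a common point generate the alternating group on the union of
their supports.  So this is an equivalence relation, and it is
$\cT$-invariant.  Take distinct joined points $p,p'$.  They are not twins.  By
Lemmas \ref{twins} and \ref{suborbits}, there are $w\in\cT$ and $s\in H$ such
that $s$ fixes $w(p')$ and moves $y=w(p)$.  Then $y$ and $s(y)$ are joined,
since both are joined to $w(p')$.  By primitivity of $H$ on $y+\bZ$, the point
$y$ is joined to $g(y)$.  Let $c$ be special on the zone of $y$ and move both
$y$ and $g(y)$.

It remains to bring this cycle to $z$.  By primitivity and compactness, there
is a finite set $S'\subset H$ such that, for every $x\in X$, the edges
$\{s(x),sg(x)\}$, $s\in S'$, connect all points between $x$ and $g(x)$.  Let
$v\in\cT$ map the zone of $y$ onto the zone of $z$.  As $g$ is positive, there
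is $m_0=O(\rho)$ such that the points $v^{-1}(z)$, $v^{-1}(z+1)$,
$v^{-1}(z+2)$ lie between $g^{-m_0}(y)$ and $g^{m_0}(y)$.  Consider the
conjugates of $c$ by the elements $vsg^m$, where $s\in S'$ and $|m|\le m_0$.
For every sequence of choices of $s$ and $m$, the conjugate is special on the
zone of $z$.  Hence there is a sequence of integers $R\le\rho^{1.5}$ with
$R/\rho\to\infty$ such that the following holds for almost all $N$.  Each of
these conjugates acts on $\Om[-2R,2R]$ as a cycle of length $3$ on $O$,
repeated on the twins and supported in $\Om[-R/2,R/2]$.  It also preserves the
half-lines $z_i^++R$ and $z_i^+-R$, because it is tame of index $0$ and so
moves no point across a fixed interval of length $R$.

These properties of acting in parallel on twins and preserving half-lines pass
to arbitrary products, however long.  By the choice of $S'$ and $m_0$, the
supports of our cycles on $O$ form a hypergraph in which $z$, $z+1$, $z+2$
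belong to one component.  So for almost all $N$ some product $h$ of the
conjugates preserves the same half-lines and acts on $\Om[-R,R]$ as $\si$,
repeated on the twins.  The position of a twin of $z$ on another line tends to
infinity in absolute value, since otherwise this twin would be a point of
$\Om$ equal to $z$.  Therefore $h(y^+)=\si(y^+)$ for all $y\in Z$ and almost
all $N$.
\end{proof}

\begin{proposition}\label{FA-holds}
The group $H$ has Property \ref{prop-FA}.
\end{proposition}

\begin{proof}
Let $\Om$ be a finite union of lines.  Call a finitely supported permutation
$\si$ of $\Om$ that preserves lines \emph{approximable} on $\Om$ if the
requirement of Property \ref{prop-FA} can be met for every finite
$Z\subset\Om$.  Products of approximable permutations are approximable.  So,
for the line $O$ of Proposition \ref{one-line}, all even finitary permutations
of $O$ are approximable on $\Om$.  The odd ones are approximable too, since we
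can multiply by a transposition of two adjacent points far from $Z$.

We show by induction on the number of lines that every $\si$ is approximable
on $\Om$.  We may assume that $\Om\ne O$ and that $Z$ meets every line of
$\Om$.  By induction, there is $h\in H$ with $h(z^+)=\si(z^+)$ for
$z\in Z\setminus O$.  In particular, $I(h)=0$.  The sets $h^{-1}\si(z^+)$,
$z\in Z\cap O$, are nested and satisfy $[z^+:h^{-1}\si(z^+)]=0$.  Hence they
are the images of the sets $z^+$ under a single finitary permutation $\tau$ of
$O$.  If $h'\in H$ approximates $\tau$ on $Z$, then $hh'$ approximates $\si$
on $Z$.
\end{proof}

\section{Finite subgroups}\label{sect-finite}

Property \ref{prop-FA} controls an element of $H$ at finitely many points
only.  In this section we pass from it to elements of small support.  We need
two consequences of the classification of finite simple groups.

\begin{theorem}[Liebeck, Saxl {\cite[Theorem 2]{LS}}]\label{LS}
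Suppose a finite primitive group $P$ of degree $n$ has a nontrivial element
that moves fewer than $n/3$ points.  Then
$\Alt(m)^r\subset P\subset\Sym(m)\wr\Sym(r)$ for some $m\ge5$ and $r\ge1$, and
$P$ acts in the product action on $r$-tuples of $j$-element subsets of
$\{1,\dots,m\}$, where $1\le j\le m/2$.
\end{theorem}

\begin{theorem}[see {\cite[Chapter 7]{DM}}]\label{six}
A $6$-transitive subgroup of $\Sym(m)$ contains $\Alt(m)$.
\end{theorem}

\begin{lemma}\label{localize}
Let $H$ have Property \ref{prop-FA}.  Let $Z$ be a set of $10$ points on one
line, and let $U_z$, $z\in Z$, be disjoint clopen neighborhoods of these
points.  Then there are clopen sets $W_z$ with $z\in W_z\subset U_z$ and a
subgroup $E\subset H$ that preserves $Z$, covers $\Alt(Z)$, fixes all points
outside $\bigcup_zW_z$, and satisfies $h(W_z)=W_{h(z)}$ for all $h\in E$.
\end{lemma}

\begin{proof}
Take a point $x_0$ on another line, and let $\Lambda$ be the group of elements
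of $H$ that preserve both $x_0^+$ and $Z$.  By (F3), it is locally finite.  We
first construct two finite subgroups $F_0\subset F$ of $\Lambda$.

By Property \ref{prop-FA} and compactness, there is a finite subgroup
$F_0\subset\Lambda$ such that
\begin{equation}\label{F0}
(F_0)_y\text{ covers }
\begin{cases}
\Alt(Z\setminus\{z\}) & \text{if $y\in U_z$,}\\
\Alt(Z) & \text{if $y\notin\bigcup_zU_z$.}
\end{cases}
\end{equation}
Here the first case means that the image in $\Sym(Z)$ contains
$\Alt(Z\setminus\{z\})$.  By (F3), $F_0\subset\prod_T\Sym(T)$ for a
Kakutani--Rokhlin partition.  We may assume that all towers have at least $20$
levels and that $Z$ lies in one orbit of this product.  Split the tower
containing $Z$ into two, one of which consists of the $10$ levels meeting $Z$.
The product over the new towers still contains $F_0$, and it preserves $Z$ and
$x_0^+$.  Put $\Gamma=\prod_T\Alt(T)$ for the new towers.  Replacing $F_0$ by
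its commutator subgroup, we keep \eqref{F0} and get $F_0\subset\Gamma$.

By Property \ref{prop-FA}, for any $\gamma\in\Gamma$ and any $12$ points there
is an element of $\Lambda$ that agrees with $\gamma$ at these points.  It then
agrees with $\gamma$ in a neighborhood of them.  By compactness of $X^{12}$,
all these elements can be taken from one finite group $F$ with
$F_0\subset F\subset\Lambda$.  Thus $F$ has the same orbits on $X^{12}$ as
$\widehat F=\langle F,\Gamma\rangle$.

Let $W$ be the set of points $y$ such that $F_y$ does not cover $\Alt(Z)$.  It
is clopen, $F$-invariant and contains $Z$.  By \eqref{F0}, it is the union of
the sets $W_z=W\cap U_z$, and for $y\in W_z$ the only point of $Z$ fixed by
$F_y$ is $z$.  Hence $h(W_z)=W_{h(z)}$ for $h\in F$.  We are going to prove
that for every orbit $O$ of $F$ outside $W$, the pointwise stabilizer of $O$
in $F$ covers $\Alt(Z)$.  These stabilizers are finitely many normal subgroups
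of $F$.  So by Lemma \ref{cover} their intersection is the required group $E$.

The finite set $O$ is also an orbit of $\widehat F$.  In a maximal chain of
$\widehat F$-invariant partitions of $O$, choose consecutive members $\cB$ and
$\cC$, with $\cB$ finer, such that $\Gamma$ acts trivially on $\cC$ and
nontrivially on $\cB$.  For $C\in\cC$, the stabilizer of $C$ in $\widehat F$
induces a primitive group $P_C$ on the parts of $\cB$ contained in $C$.  All
the groups $P_C$ are permutation isomorphic.

Every orbit of $\Alt(T)$ on $\cB$ is trivial or natural.  So a cycle of length
$3$ in $\Alt(T)$ moves at most $3/10$ of the parts in any $C$.  Thus Theorem
\ref{LS} applies to $P_C$.  An element of $P_C$ that permutes the $r$
coordinates nontrivially moves at least $4/5$ of the points.  Hence our cycles
act as elements of $\Sym(m)^r$, and even of $\Alt(m)^r$ since they have order
$3$.  In particular, $m\ge10$.  Let $N$ be the group of elements of $F$ that
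preserve every $C\in\cC$ and act on it as elements of $\Alt(m)^r$.  Then $N$
is normal in $F$ and contains $F_0$.  So $N$ covers $\Alt(Z)$.

Fix a part $C$ and one of its $r$ coordinates.  We claim that their stabilizer
in $F$ acts $6$-transitively on the corresponding set $\{1,\dots,m\}$.  For a
point $i$ of this set, take two $r$-tuples that differ only in our coordinate,
where their entries $J,J'$ satisfy $J\setminus J'=\{i\}$.  Let an element of
$\widehat F$ stabilize $C$ and the coordinate.  Any element of $F$ that agrees
with it on these two parts of $\cB$ also stabilizes $C$ and the coordinate,
and has the same value at $i$.  Since $F$ and $\widehat F$ have the same
orbits on $X^{12}$, the claim follows.  By Theorem \ref{six} and normality of
$N$, the projection of $N$ to each coordinate is trivial or equal to
$\Alt(m)$.

Let $N_0$ be the kernel of the action of $N$ on $\cB$.  Then $N/N_0$ is a
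subdirect product of copies of $\Alt(m)$.  So it is a direct product of such
copies, and each of its simple quotients is given by a coordinate.

Let us show that $N_0$ covers $\Alt(Z)$.  Otherwise it acts trivially on $Z$,
by Lemma \ref{cover}.  Then $m=10$, and for some coordinate the action of $N$
on $\{1,\dots,m\}$ is isomorphic to its action on $Z$, by a unique bijection.
Call such coordinates \emph{linked}.  The group $F$ permutes the linked
coordinates, compatibly with their identifications with $Z$.  So every
$C\in\cC$ has a linked coordinate.  It assigns to each point $y\in C$ a
$j$-element subset of $Z$, which is invariant under $(F_0)_y\subset N$.  By
\eqref{F0}, we have $y\in U_z$ for some $z$, and this subset is $\{z\}$,
whichever linked coordinate of $C$ is used.  Therefore $F_y$ fixes $z$.  This
contradicts $y\notin W$.

Finally, take a part $B\in\cB$ moved by some $\Alt(T)$.  It lies in the union
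of the levels of $T$.  If it met two levels, it would be preserved by the
stabilizers of both levels in $\Alt(T)$, which generate $\Alt(T)$.  So $B$ lies
in one level.  Hence, for $y\in B$, the group $(F_0)_y$ fixes $B$ pointwise.
Thus the pointwise stabilizer $F_{(B)}$ acts nontrivially on $Z$.  It is
normalized by $N_0$, so it covers $\Alt(Z)$.  By conjugation, the same is true
for every $B\in\cB$.  By Lemma \ref{cover}, each normal subgroup
$N_0\cap F_{(B)}$ of $N_0$ covers $\Alt(Z)$, and so does their intersection.
This intersection fixes $O$ pointwise.
\end{proof}

\begin{proposition}\label{FA-implies-LC}
Property \ref{prop-FA} implies Property \ref{prop-LC}.
\end{proposition}

\begin{proof}
Given a point $x$, a neighborhood $U$ and a proper closed subset of $X$,
choose sets $Z,Z'$ of $10$ points on the line of $x$ such that
$Z\cap Z'=\{x\}$ and the other $18$ points lie outside the closed set.  Choose
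small disjoint clopen neighborhoods of the $19$ points.  Apply Lemma
\ref{localize} to $Z$ and to $Z'$, and take elements $a$ and $b$ of the two
resulting groups that move $x$.  Their supports meet in the set
$V=W_x\cap W'_x$, and both $a(V)$ and $b(V)$ are disjoint from $V$.  By Lemma
\ref{commutator}, $[a,b]$ is a $3$-cycle with base $V$, as required.
\end{proof}

\section{Odometers}\label{sect-odometer}

In this section $f$ is an odometer and $H$ has Property \ref{prop-J}.  Now
every finitely generated subgroup of $\cG$ is virtually abelian, so there is
nothing to count.  We use abelian subgroups instead.

Call $q$ a \emph{period} if $X$ splits into $q$ clopen sets permuted
cyclically by $f$.  These sets are the \emph{$q$-classes}.  Any finitely many
locally constant functions are constant on the $q$-classes for some period
$q$.  If $n_h$ is constant on $q$-classes, then $h$ commutes with $f^q$ and
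permutes the classes.  If, moreover, $n_h$ is divisible by $q$, we call $h$ a
\emph{translation}.  Every element of $\cG$ has a positive power that is a
translation.

Let $\cV$ be the set of functions $X\to\bQ$ some positive multiple of which is
the cocycle of a translation in $H$.  Suitable powers of two translations
preserve the same classes, and their cocycles add under multiplication.  Hence
$\cV$ is a vector space.  It is invariant under composition with elements of
$H$.  Let $\mu$ be the invariant probability measure.

\begin{lemma}\label{small-translations}
The space $\cV$ contains the constants and separates points.  Every nonempty
clopen set contains the support of a nontrivial translation from $H$.
\end{lemma}

\begin{proof}
By Lemma \ref{suborbits}, some translation in $H$ has a fixed point and
nonzero index.  Its cocycle is a nonconstant function in $\cV$ with nonzero
mean.  A linking set in $H$ generates a group that acts transitively on the
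$q$-classes for all sufficiently divisible periods $q$.  Averaging over this
finite permutation group shows that $\cV$ contains the constants.

If $\cV$ does not separate points $x\ne y$, then it does not separate $x$ from
its images under $H_y$.  By Lemma \ref{suborbits} and primitivity, all
functions in $\cV$ are then constant on the line of $x$, and hence on $X$.
This is a contradiction.

Let $U$ be clopen and $x\in U$.  By compactness, there are translations
$a_1,\dots,a_r\in H$ that move $x$ and whose sets of fixed points cover
$X\setminus U$.  Passing to powers, we may assume that their cocycles are
constant on $q$-classes and divisible by $q$, for a common period $q$.  The
operators $A_i\psi=\psi\circ a_i$ commute.  For $\psi\in\cV$, the function
$\psi'=(A_1-1)\cdots(A_r-1)\psi$ belongs to $\cV$ and vanishes outside $U$.  On
the $q$-class of $x$, the operator $A_i$ is the shift by
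$p_i=n_{a_i}(x)\ne0$.  Let $A$ be the shift by $p=|p_1\cdots p_r|$.  If
$\psi'=0$, then $(A-1)^r\psi=0$ on this class.  Since some power of $A$ fixes
$\psi$, this implies that $(A-1)\psi=0$ there.  So $\psi'\ne0$ for any
$\psi\in\cV$ that separates $x$ and $x+p$.
\end{proof}

\begin{proposition}\label{odometer-LC}
The group $H$ has Property \ref{prop-LC}.
\end{proposition}

\begin{proof}
Fix $\ep>0$.  By Lemma \ref{small-translations} and compactness, there is a
finite set $\cA\subset H$ of translations whose supports generate a partition
of $X$ into sets of diameter less than $\ep$.  We include in $\cA$ a
nontrivial translation $a_0$ with $\mu(\supp(a_0))<1/3$.  Let
$L=\max_{a\in\cA}\|a\|$, and let $n_0$ be much larger than $L$.

A finitely generated transitive group preserves only finitely many partitions
of a given line into at most $n_0$ parts.  As $H$ is primitive, it has a
finitely generated subgroup $K\supset\cA$ that is transitive on lines and
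preserves no partition of that line into $2,\dots,n_0$ parts.  Take a period
$q>1$ such that all cocycles of $K$ are constant on $q$-classes, and a
primitive quotient of the action of $K$ on these classes.  This gives a
$K$-invariant partition $\cB$ of $X$ into $n>n_0$ clopen sets of measure
$1/n$, on which $K$ induces a primitive group $P$.

Let $a\in\cA$.  A closed $a$-invariant set that contains a point
$y\in\supp(a)$ contains the closure of $y+n_a(y)\bZ$, so it has measure at
least $1/L$.  Hence the $\langle a\rangle$-orbit of any part meeting
$\supp(a)$ consists of at least $n/L>1$ parts.  Such a part contains no fixed
point of $a$.  Thus every part either is fixed pointwise by $a$, or lies in
$\supp(a)$ and is moved by $a$.  In particular, all parts have diameter less
than $\ep$, and $a_0$ acts nontrivially on $\cB$ and moves fewer than $n/3$
parts.

So $P$ is as in Theorem \ref{LS}.  It preserves the connected graph in which
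two $r$-tuples are adjacent if they differ by the exchange of one element in
one coordinate.  This graph has valency $rj(m-j)$.  Some edge joins a part
fixed by $a_0$ to a part moved by $a_0$.  Therefore
\[
rj(m-j)\ge\frac nL=\frac1L\binom mj^{r}.
\]
If $n_0$ is large enough, this forces $r=j=1$.  Thus $P\supset\Alt(\cB)$.

Let $K_{(B)}$ be the pointwise stabilizer of a part $B$.  It is normal in the
set stabilizer of $B$, and it contains $a_0$ if $B$ is disjoint from
$\supp(a_0)$.  By Lemma \ref{cover} and conjugation, $K_{(B)}$ covers
$\Alt(\cB\setminus\{B\})$ for every $B$.  Let $\Delta\subset\cB$ consist of five
parts, and let $K_\Delta$ be the group of elements of $K$ that preserve every
part outside $\Delta$.  For $B\notin\Delta$, the subgroup $K_\Delta\cap K_{(B)}$
is normal in $K_\Delta$ and covers $\Alt(\Delta)$.  By Lemma \ref{cover}, the
intersection of these subgroups covers $\Alt(\Delta)$.  It is supported in the
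union of the parts from $\Delta$.

Now choose $\Delta$ and $\Delta'$ whose only common part is the one containing
a given point $x$, and whose other parts avoid a given proper closed set.
This is possible when $\ep$ is small.  As in the proof of Proposition
\ref{FA-implies-LC}, a commutator gives the required $3$-cycle.
\end{proof}

\section{Maximal subgroups}\label{sect-max}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{main2}]
The hypotheses and the conclusion are invariant under conjugation in $\cG$.
If $f$ is not an odometer, a conjugate of $H$ has Property \ref{prop-LC} by
Propositions \ref{FA-holds} and \ref{FA-implies-LC}.  If $f$ is an odometer,
$H$ has this property by Proposition \ref{odometer-LC}.  It remains to apply
Proposition \ref{LC-suffices}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Proposition \ref{imprimitive}, we may assume that $H$ is primitive on every
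line.  An infinite primitive group is not regular, so distinct points of a
line have distinct stabilizers.  By Proposition \ref{straighten}, after a
conjugation we have $H\subset\cG^\pi$ for a factor map $\pi:X\to Y$ whose
fibers are the sets of points with equal stabilizers.  The map $\pi$ sends
lines bijectively onto lines.  Hence $H$, as a subgroup of
$\F(\langle f_Y\rangle)$, has Property \ref{prop-J}.  By Theorem \ref{main2},
$H\supset(\cG^\pi)'$.
\end{proof}

Two observations simplify matters when $f\in H$.  First, $H_x=H_y$ if and only
if $n_h(x)=n_h(y)$ for all $h\in H$, because $f^{-j}h$ fixes $x$ exactly when
$n_h(x)=j$.  Second, a nontrivial $H$-invariant partition of a line must be
the partition into residue classes modulo some $k\ge2$.  An element $h$
preserves this partition if and only if $n_h\circ f^k\equiv n_h\pmod k$ on the
line, or equivalently on $X$.

\begin{proof}[Proof of Corollary \ref{main4}]
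By these observations, the two conditions say exactly that
$\langle f,h\rangle$ has Property \ref{prop-J}.  They are sufficient by
Theorem \ref{main2}.  They are necessary because $\cG'$ is primitive on every
line and has pairwise distinct point stabilizers.
\end{proof}

\begin{lemma}\label{type-iii}
Let $\pi:X\to Y$ be a factor map.  The group $\cG^\pi$ is maximal in $\cG$ if
and only if $\pi$ is prime and induces a surjection
$K^0(Y)/2K^0(Y)\to K^0(X)/2K^0(X)$.
\end{lemma}

\begin{proof}
By (F2), applied to both systems, the surjectivity condition is equivalent to
$\cG^\pi\cG'=\cG$.  Suppose $\cG^\pi$ is maximal.  Then $\pi$ is not injective,
so $\cG'\not\subset\cG^\pi$, and therefore $\cG^\pi\cG'=\cG$.  A proper
intermediate factor would give a proper intermediate subgroup, so $\pi$ is
prime.

Conversely, suppose both conditions hold and $\cG^\pi\subset H\subset\cG$.
Then $H$ contains $f$ and is $2$-transitive on lines.  Identifying points at
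which all cocycles of $H$ agree, we get a factor map through which $\pi$
factors.  Since $\pi$ is prime, this map either has the same fibers as $\pi$
or is injective.  In the first case, $H=\cG^\pi$.  In the second case,
$H\supset\cG'$ by Theorem \ref{main2}, and so $H=\cG$.
\end{proof}

\begin{lemma}\label{type-iv}
If $p$ is prime and $f^p$ is minimal, then $\cM_p$ is maximal in $\cG$.
\end{lemma}

\begin{proof}
The subgroup $\cM_p$ is proper, since it contains no $\de_{U;f}$ with small
nonempty $U$.  It contains $f$ and all $\de_{U;f^{\pm p}}$.  So
$\cM_p\cG'=\cG$ by (F2).  For any points $x\ne y$, one of the elements
$\de_{U;f^{\pm p}}$ fixes $y$ and maps $x$ to $x\pm p$.  Hence distinct points
have distinct stabilizers, and the only nontrivial $\cM_p$-invariant partition
of a line is the one into residue classes modulo $p$.  If $h$ preserves this
partition, then $n_h$ modulo $p$ is $f^p$-invariant and therefore constant.
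Thus any subgroup strictly containing $\cM_p$ has Property \ref{prop-J}.  By
Theorem \ref{main2}, it contains $\cM_p\cG'=\cG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By \cite[Theorems 1.1--1.5 and 1.7]{GV}, the maximal subgroups that do not act
minimally are exactly the groups of type (i), and the groups of type (ii) are
maximal.  The groups of types (iii) and (iv) are maximal by Lemmas
\ref{type-iii} and \ref{type-iv}.  Those of type (v) are obviously maximal.

Let $H$ be a maximal subgroup that acts minimally.  If $H\supset\cG'$, then
$H$ is of type (v).  Otherwise $H\cG'=\cG$, so $H$ contains an element of
index $1$ and Theorem \ref{main3} applies.  If a conjugate of $H$ lies in a
group of type (ii) or (iv), then it equals that group.  In the remaining case,
a conjugate of $H$ lies between $(\cG^\pi)'$ and $\cG^\pi$.  Here $\pi$ is not
injective, because $H\not\supset\cG'$.  So $\cG^\pi$ is a proper subgroup and
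equals the conjugate of $H$.  By Lemma \ref{type-iii}, it is of type (iii).
\end{proof}

\begin{remark}\label{conjecture-remark}
A group of type (iii) is the stabilizer of the partition of $X$ into the
fibers of $\pi$.  So all types except (iv) are of the kinds predicted in
\cite[Conjecture 1.8]{GV}.  A group $\cM_p$ of type (iv) is of none of these
kinds.  It acts minimally, and it does not contain $\cG'$, so it is not a
normal subgroup of prime index.  Suppose it preserves a partition into closed
sets, and some part contains points $x\ne y$.  The stabilizer of $y$ in
$\cM_p$ moves $x$ to every point of $x+p\bZ$ other than $y$.  These points are
dense, so the part is all of $X$.
\end{remark}

\end{document}
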